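\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{expl}{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^{d}}
\newcommand{\Td}{\mathbb{T}^{d}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
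\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\op}[1]{\mathbf{op}\left(#1\right)}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The sharp threshold for the EPDiff equation]{The sharp threshold for global well-posedness of the fractional order EPDiff equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the orders for which right-invariant Sobolev metrics on diffeomorphism groups are geodesically complete. On $\Rd$ and on the torus $\Td$, the EPDiff equation of the $H^{s}$-metric is locally well-posed for every real $s\ge0$, and it is globally well-posed if and only if $s\ge d/2+1$. This proves the Sobolev case of a conjecture of Bauer, Preston and Valletta. For $s\ge1/2$ the same threshold holds on every closed Riemannian manifold. At and above the threshold, global existence holds for all positive elliptic inertia operators. For $1/2\le s<d/2+1$, asymptotically self-similar blow-up from smooth data is obtained as soon as the principal symbol is isotropic at a single point.
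\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Arnold~\cite{Arn} and of Ebin and Marsden~\cite{EM}, many equations of hydrodynamics have been studied as geodesic equations of right-invariant metrics on diffeomorphism groups. For the full diffeomorphism group of a $d$-dimensional manifold $M$, the geodesic equation is the EPDiff equation. Whether its smooth solutions exist for all time depends on the order $s$ of the metric. This is already visible in dimension one:
\begin{itemize}
\item for $s=0$ one obtains Burgers' equation, which forms shocks;
\item the homogeneous metric of order $1/2$ gives the modified Constantin--Lax--Majda equation, whose solutions can blow up~\cite{CC,BKP1};
\item for $s=1$ one obtains the Camassa--Holm equation, which exhibits wave breaking~\cite{CE};
\item for $s=3/2$ all smooth solutions on the circle are global~\cite{PW,BKP2}.
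\end{itemize}

Bauer, Escher and Kolev~\cite{BEK} proved that on $\Rd$ and $\Td$ the equation is locally well-posed for $s\ge1/2$ and globally well-posed for $s>d/2+1$. This was extended to closed manifolds in~\cite{BBCEK}. Bauer, Preston and Valletta~\cite{BPV2} conjectured that on $\Rd$ global well-posedness holds exactly when $s\ge d/2+1$, for Sobolev inertia operators of any real order and, more generally, for all positive elliptic ones.

For the inertia operator $(1-\Delta)^{s}$ on $\Rd$, blow-up is known for $s=0$~\cite{CL}, for $s=1$~\cite{LYZ}, and for $s=2$, $d\ge3$~\cite{BPV1}. For the homogeneous operator $(-\Delta)^{s}$ it was proved for integers $s<d/2+1$ in~\cite{BPV2}, and recently for real $s\in[1,d/2+1)$ by Bauer, Habermann, Preston and Valletta~\cite{BHPV}. The latter article records the remaining orders of $(1-\Delta)^{s}$ as open, and it records global existence at the critical order only for $d=1$. For $s\ge1$ these blow-up proofs use radial solutions on $\Rd$, which have no counterpart on the torus or on a general manifold. In this article we establish the conjectured threshold.

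\begin{thm}\label{thm:main}
Let $M$ be $\Rd$ or $\Td$ and $s\ge0$, or let $M$ be any closed Riemannian manifold of dimension $d$ and $s\ge1/2$. Equip $\Diff(M)$ with the right-invariant $H^{s}$-metric, whose inertia operator is $(1-\Delta)^{s}$.
\begin{enumerate}
\item Every initial condition in $T\Diff(M)$ determines a unique maximal smooth geodesic.
\item All geodesics exist for all time if and only if $s\ge d/2+1$.
\end{enumerate}
\end{thm}

For $s\ge1/2$ we treat much more general inertia operators, and we describe the singularity. The class $\mathcal{E}^{2s}(M)$ of positive elliptic operators and the notion of isotropy are defined in Section~\ref{sec:EPDiff}.

\begin{thm}\label{thm:general}
Let $M$ be $\Rd$ or a closed Riemannian manifold of dimension $d$, and let $A\in\mathcal{E}^{2s}(M)$ with $s\ge1/2$.
\begin{enumerate}
\item If $s\ge d/2+1$, all smooth solutions of the EPDiff equation are global.
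\item If $s<d/2+1$ and $A$ is isotropic at some point $x_{0}$, there is a smooth solution $u$ which blows up at $x_{0}$ at a finite time $T$. More precisely, there are a particle trajectory $X(t)\to x_{0}$ and a constant $c=c(d,s)>0$ such that
\[
(T-t)\,\nabla u(t,X(t))\longrightarrow-c\,\Id\qquad\text{as }t\nearrow T.
\]
\end{enumerate}
\end{thm}

\begin{rem}
Isotropy is a condition on the principal symbol at one point, and it is automatic for classical operators when $d=1$. We do not prove blow-up for operators which are nowhere isotropic. That part of~\cite[Conjecture~1]{BPV2} remains open.
\end{rem}

The critical case is short and follows the logarithmic interpolation argument of Brezis and Gallou\"et~\cite{BG}. The main work lies in part (2) of Theorem~\ref{thm:general}. We first construct a smooth self-similar solution of the scale-invariant equation, by a fixed point argument in a class of monotone functions. This strategy was used by Huang, Qin, Wang and Wei~\cite{HQWW} for one-dimensional vorticity models. We then prove that the profile is stable up to finitely many directions and transplant it to $M$. Here we follow the scheme of Merle, Rapha\"el, Rodnianski and Szeftel~\cite{MRRS}; see also~\cite{CGSS} for its use on a torus and~\cite{Chen,SWZZ} for the incompressible Euler equations. Asymptotically self-similar blow-up for the Camassa--Holm equation was obtained in~\cite{KKY}.

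\medskip
\paragraph{\textbf{Outline of the article.}}
Section~\ref{sec:EPDiff} introduces the inertia operators and the local theory, and Section~\ref{sec:global} proves global existence. The profile is constructed in Section~\ref{sec:profile}, and the linearization around it is studied in Section~\ref{sec:linear}. Blow-up is proved in Section~\ref{sec:blowup}. Section~\ref{sec:low} treats the orders below $1/2$ by a virial identity and completes the proof of Theorem~\ref{thm:main}. The proof of a weighted operator estimate is deferred to Appendix~\ref{sec:app}.

\section{The EPDiff equation}\label{sec:EPDiff}

\subsection{Inertia operators}

Throughout, $M$ is $\Rd$ or a closed Riemannian manifold of dimension $d$, and $H^{\infty}$ is the space of vector fields lying in every Sobolev space. The group $\Diff(M)$ consists of the smooth diffeomorphisms $\varphi$ of $M$, with $\varphi-\mathrm{id}\in H^{\infty}$ if $M=\Rd$. We write $\jb{y}=(1+\abs{y}^{2})^{1/2}$ and $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$, and $B_{R}$ is the ball of radius $R$ about the origin.

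\begin{defn}
The class $\mathcal{E}^{2s}(M)$ consists of the real, $L^{2}$-symmetric pseudo-differential operators $A$ on vector fields, with symbols in $S^{2s}_{1,0}$ (uniformly in $x$ if $M=\Rd$), such that $\langle Au,u\rangle_{L^{2}}\gtrsim\norm{u}_{H^{s}}^{2}$. Such an operator is \emph{isotropic at $x_{0}$} if it is classical and its principal symbol satisfies, for some $c_{0}>0$,
\[
a(x_{0},\xi)\,\xi=c_{0}\abs{\xi}^{2s}\xi,\qquad\xi\in T^{*}_{x_{0}}M\cong T_{x_{0}}M,\quad\xi\neq0.
\]
\end{defn}

The inverse of $A\in\mathcal{E}^{2s}(M)$ is a pseudo-differential operator of order $-2s$; on $\Rd$ this follows from~\cite{Bea}.

\begin{expl}
The operator $(1-\Delta)^{s}$, with $-\Delta$ the Bochner or the Hodge Laplacian, is isotropic at every point. So is every classical operator in $\mathcal{E}^{2s}(M)$ whose principal symbol at each point is equivariant under the orthogonal group. For $d=1$ this means every classical operator in the class.
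\end{expl}

A curve $\varphi(t)$ is a geodesic of the right-invariant metric defined by $A$ if and only if $u=\varphi_{t}\circ\varphi^{-1}$ solves the EPDiff equation
\begin{equation}\label{eq:EPDiff}
m_{t}+\Lie_{u}m=0,\qquad m=Au,\qquad\Lie_{u}m:=\nabla_{u}m+(\nabla u)^{t}m+(\dive u)m,
\end{equation}
see~\cite{BEK,BBCEK}. A solution $u\in C^{\infty}(J,H^{\infty})$ has a flow in $\Diff(M)$ on the whole interval $J$, so it suffices to study~\eqref{eq:EPDiff}. The energy $E=\langle Au,u\rangle_{L^{2}}$ is conserved. If $m$ is regarded as a one-form density, $\Lie_{u}m$ is its Lie derivative. Hence $\Lie_{u}m$ has the Euclidean expression in every chart, and $m$ is transported by the flow:
\begin{equation}\label{eq:transport}
m(t)\circ\varphi=(\det d\varphi)^{-1}(d\varphi)^{-t}\,m(0),\qquad\varphi(0)=\mathrm{id}.
\end{equation}

\subsection{Local well-posedness}

Fix an integer $k_{0}>d/2+1$. The following statement is essentially known~\cite{BEK,BBCEK}. We recall the estimates behind it, since they will be used again.

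\begin{prop}\label{prop:local}
Let $A\in\mathcal{E}^{2s}(M)$ with $s\ge1/2$. Every $u_{0}\in H^{\infty}$ determines a unique maximal solution $u\in C^{\infty}(J,H^{\infty})$ of~\eqref{eq:EPDiff}. On each compact subinterval of $J$, the solutions with nearby data exist and depend continuously on the data in $H^{\infty}$. If $T=\sup J<\infty$, then
\begin{enumerate}
\item $\norm{m(t)}_{H^{k_{0}}}$ is unbounded as $t\nearrow T$;
\item $\int_{0}^{T}\norm{u}_{C^{1}}\,dt=\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $2s\ge1$, we have $\norm{u}_{H^{k+1}}\lesssim\norm{m}_{H^{k}}$. Differentiate~\eqref{eq:EPDiff} $k$ times, integrate the transport term by parts and apply Moser's product inequality. This gives
\begin{equation}\label{eq:Moser}
\begin{aligned}
\tfrac{d}{dt}\norm{m}_{L^{2}}&\lesssim\norm{u}_{C^{1}}\norm{m}_{L^{2}},\\
\tfrac{d}{dt}\norm{m}_{H^{k}}&\lesssim\left(\norm{u}_{C^{1}}+\norm{m}_{L^{\infty}}\right)\norm{m}_{H^{k}}.
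\end{aligned}
\end{equation}
For two solutions we have $(m-m')_{t}+\Lie_{u}(m-m')=-\Lie_{u-u'}m'$. Therefore, for $k\ge k_{0}$,
\begin{equation}\label{eq:tame}
\begin{aligned}
\tfrac{d}{dt}\norm{m}_{H^{k}}&\lesssim\norm{m}_{H^{k_{0}}}\norm{m}_{H^{k}},\\
\tfrac{d}{dt}\norm{m-m'}_{L^{2}}&\lesssim\left(\norm{m}_{H^{k_{0}}}+\norm{m'}_{H^{k_{0}}}\right)\norm{m-m'}_{L^{2}}.
\end{aligned}
\end{equation}
Existence, uniqueness and (1) follow from~\eqref{eq:tame} by Friedrichs' regularization, as for symmetric hyperbolic systems~\cite[Chapter~16]{Tay}. Continuous dependence follows by interpolating between the two estimates. Finally, if $\int_{0}^{T}\norm{u}_{C^{1}}dt<\infty$, then $\norm{m}_{L^{\infty}}$ is bounded by~\eqref{eq:transport}, and~\eqref{eq:Moser} contradicts (1).
\end{proof}

\section{Global well-posedness at the critical order}\label{sec:global}

\begin{thm}\label{thm:critical}
Let $A\in\mathcal{E}^{2s}(M)$ with $s\ge d/2+1$. Then every smooth solution is global and satisfies $\norm{u(t)}_{C^{1}}\le C(1+\abs{t})$, with $C$ depending on $u_{0}$.
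\end{thm}

\begin{proof}
Work in finitely many charts and split the Fourier integrals of $u$ and $\nabla u$ at a frequency $R\ge e$. The Cauchy--Schwarz inequality gives
\[
\norm{u}_{C^{1}}\lesssim(\log R)^{1/2}\norm{u}_{H^{d/2+1}}+R^{-1}\norm{u}_{H^{d/2+2}}.
\]
The first norm is bounded by the conserved energy. Since $2s\ge d/2+2$, the second is bounded by a multiple of $\norm{m}_{L^{2}}$. Taking $R=e+\norm{m}_{L^{2}}$ and $Y=\log R$, we obtain $\norm{u}_{C^{1}}\lesssim Y^{1/2}$. By~\eqref{eq:Moser}, $Y'\lesssim Y^{1/2}$, so $Y\lesssim(1+t)^{2}$ for $t\ge0$. Proposition~\ref{prop:local} and time reversal complete the proof.
\end{proof}

\section{A self-similar profile}\label{sec:profile}

In Sections~\ref{sec:profile}--\ref{sec:blowup} we assume $1/2\le s<d/2+1$ and set
\[
\sigma:=2s-1\ge0,\qquad n:=d+2,\qquad\kappa:=n-2s>0.
\]

\subsection{Weighted Sobolev spaces}

For $k\in\mathbb{N}$ and $b\in\RR$, let $H^{k}_{b}$ be the Hilbert space of (vector-valued) functions on $\Rd$ with norm
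\[
\norm{f}_{k,b}^{2}=\sum_{j=0}^{k}\int\jb{y}^{2b+2j-d}\abs{\nabla^{j}f}^{2}dy.
\]
Here $\abs{\nabla^{j}f}^{2}$ is the sum of the squares of all $\partial_{i_{1}}\dotsb\partial_{i_{j}}f$. The space $C^{\infty}_{c}$ is dense. Put $\Omega_{0}=B_{2}$ and $\Omega_{j}=\{2^{j-1}<\abs{y}<2^{j+1}\}$ for $j\ge1$. Then $\norm{f}_{k,b}$ is equivalent to the $\ell^{2}$-norm of
\begin{equation}\label{eq:dyadic}
c_{j}=2^{jb}\norm{f(2^{j}\,\cdot)}_{H^{k}(2^{-j}\Omega_{j})}.
\end{equation}
For $k\ge k_{0}$ it follows that $\abs{f(y)}\lesssim\jb{y}^{-b}\norm{f}_{k,b}$ and $H^{k}_{b}\cdot H^{k}_{b'}\subset H^{k}_{b+b'}$. If $Z$ is a vector field with $Z(0)=0$, then $\abs{Z(y)}\lesssim\abs{y}\norm{\nabla Z}_{k,0}$, and Leibniz' rule gives
\begin{equation}\label{eq:product}
\norm{\Lie_{Z}f}_{k,b}\lesssim\norm{\nabla Z}_{k,0}\norm{f}_{k+1,b},\qquad
\abs{\langle\Lie_{Z}f,f\rangle_{k,b}}\lesssim\norm{\nabla Z}_{k,0}\norm{f}_{k,b}^{2}.
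\end{equation}
In the second estimate the terms $Z\cdot\nabla\nabla^{j}f$ are integrated by parts. We set
\[
\HH^{k}_{b}=H^{k}_{b}\quad\text{if }b<d,\qquad\HH^{k}_{b}=\Big\{f\in H^{k}_{b}:\int f=0\Big\}\quad\text{if }b>d.
\]

For $\nu\ge0$, let $\Sigma^{\nu}$ be the space of matrix-valued symbols $q(y,\eta)$, smooth for $\eta\ne0$, with
\[
\abs{\partial_{y}^{\alpha}\partial_{\eta}^{\alpha'}q(y,\eta)}\lesssim\jb{y}^{-\abs{\alpha}}\abs{\eta}^{-\nu-\abs{\alpha'}}\qquad\text{for all }\alpha,\alpha'.
\]
Fix a radial $\zeta\in C^{\infty}_{c}$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. We define $\op{q}f$ as the limit, for $j\to\infty$, of the pseudo-differential operators with symbols $(1-\zeta(2^{j}\eta))q(y,\eta)$ applied to $f$. For $q\in S^{0}_{1,0}$ and $f\in C^{\infty}_{c}$ this agrees with the usual definition. The next lemma is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:weighted}
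Let $0\le\nu<b<d+1$, $b\ne d$, and $q\in\Sigma^{\nu}$. For $f\in\HH^{k}_{b}$ the limit $\op{q}f$ exists in $H^{k}_{\mathrm{loc}}$, and
\[
\norm{\op{q}f}_{k,b-\nu}\lesssim\norm{f}_{k,b},
\]
with a constant controlled linearly by finitely many seminorms of $q$. If $\tilde\omega\in C^{\infty}_{c}$ equals $1$ near a closed ball $B$, then $f\mapsto\op{q}f-\op{(1-\zeta)q}(\tilde\omega f)$ is bounded from $\HH^{k}_{b}$ to $C^{\infty}(B)$. In particular $\op{q}$ is bounded from $\HH^{k}_{b}$ to $H^{k+\nu}_{\mathrm{loc}}$.
\end{lem}

\subsection{Construction of the profile}

Let $a_{*}(\eta)$ be the principal symbol of $A$ at a point of isotropy. Multiplying $A$ by a constant does not change the equation for $u$, so we may assume $a_{*}(\eta)\eta=\abs{\eta}^{2s}\eta$. The scale-invariant model of the map $m\mapsto\nabla u$ is
\[
Q_{*}:=\op{q_{*}},\qquad q_{*}(\eta):=i\eta\otimes a_{*}(\eta)^{-1}\in\Sigma^{\sigma}.
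\]

\begin{thm}\label{thm:profile}
There exist $\theta\in(0,\kappa)$ and smooth, positive, radial, radially nonincreasing functions $N,v$, depending only on $d$ and $s$, with
\[
v(0)=v_{0}:=\frac{2s+\theta}{n}<1,\qquad\abs{\nabla^{j}N}\lesssim\jb{y}^{-2s-\theta-j},\qquad\abs{\nabla^{j}v}\lesssim\jb{y}^{-\theta-j}
\]
for all $j$, such that $\bar W=-yN$ and $\bar U=-yv$ satisfy
\begin{equation}\label{eq:profile}
(\sigma+\theta)\bar W+y\cdot\nabla\bar W+\Lie_{\bar U}\bar W=0,\qquad\nabla\bar U=Q_{*}\bar W.
\end{equation}
\end{thm}

\begin{proof}
With $r=\abs{y}$ we compute $\Lie_{\bar U}\bar W=y\,(rvN'+nvN+2rv'N)$. So the first equation in~\eqref{eq:profile} reads
\begin{equation}\label{eq:ODE}
(1-v)\,rN'=\big(2rv'-n(v_{0}-v)\big)N.
\end{equation}
We shall solve it together with $v=(-\Delta)^{-s}N$ on $\RR^{n}$, where $(-\Delta)^{-s}$ is convolution with a positive multiple of $\abs{x}^{-\kappa}$. The unknown will be $h=(v_{0}-v)/(1-v_{0})$, for which the equations no longer contain $\theta$.

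(a) \emph{A fixed point.} Put $\lambda=2s-1/2$ and $h_{1}=\lambda/(n-\lambda)$, so that $nh_{1}/(1+h_{1})=\lambda$. For $\Lambda\ge h_{1}$, let $\mathcal{C}$ be the set of nondecreasing functions $h$ on $[0,\infty)$ with
\[
h(0)=0,\qquad h(1)=h_{1},\qquad\abs{h(r)-h(r')}\le\Lambda\abs{r-r'}^{1/2}.
\]
This set is nonempty, convex, and compact for locally uniform convergence. For $h\in\mathcal{C}$ define
\begin{equation}\label{eq:Nh}
N_{h}(r)=\Big(\frac{1+h_{1}}{1+h(r)}\Big)^{2}\exp\Big(-n\int_{1}^{r}\frac{h}{1+h}\,\frac{d\rho}{\rho}\Big).
\end{equation}
This function is continuous and nonincreasing on $[0,\infty)$, and $N_{h}(1)=1$. Since $h\le h_{1}$ on $[0,1]$ and $h\ge h_{1}$ on $[1,\infty)$,
\begin{equation}\label{eq:Nbound}
N_{h}(r)\le(1+h_{1})^{2}r^{-\lambda}\qquad\text{for all }r>0.
\end{equation}
Consider the radial function
\[
\Psi_{h}(x)=\int_{\RR^{n}}\big(\abs{z}^{-\kappa}-\abs{x-z}^{-\kappa}\big)N_{h}(\abs{z})\,dz.
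\]
For $x,x'\in\RR^{n}$ put $g(z)=\abs{z}^{-\kappa}\min(1,\abs{x-x'}/\abs{z})$. Then
\[
\abs{\abs{x-z}^{-\kappa}-\abs{x'-z}^{-\kappa}}\lesssim g(x-z)+g(x'-z).
\]
We use~\eqref{eq:Nbound}, the Hardy--Littlewood rearrangement inequality and $\kappa+\lambda=n-1/2$. They show that the integral converges absolutely and that
\[
\abs{\Psi_{h}(x)-\Psi_{h}(x')}\lesssim\int g(z)\abs{z}^{-\lambda}dz=C\abs{x-x'}^{1/2},
\]
with constants independent of $h$ and $\Lambda$.

Let $\psi(\abs{x})=\int_{B_{1}}(\abs{z}^{-\kappa}-\abs{x-z}^{-\kappa})\,dz$. This function vanishes at $0$ and is strictly increasing, as one sees by reflecting in hyperplanes. If $R(t)$ is the radius of the ball $\{N_{h}>t\}$, then
\begin{equation}\label{eq:cake}
\Psi_{h}(r)=\int_{0}^{N_{h}(0)}R(t)^{2s}\,\psi\big(r/R(t)\big)\,dt.
\end{equation}
Thus $\Psi_{h}$ is nondecreasing. For $1/2<t<1$ we have $1\le R(t)\le R_{1}:=(2(1+h_{1})^{2})^{1/\lambda}$, whence $\Psi_{h}(1)\ge\psi(1/R_{1})/2$. This bound is also independent of $\Lambda$. For large $\Lambda$ the map $h\mapsto h_{1}\Psi_{h}/\Psi_{h}(1)$ therefore sends $\mathcal{C}$ to itself. It is continuous by~\eqref{eq:Nbound} and dominated convergence. The Schauder--Tychonoff theorem gives $h\in\mathcal{C}$ and $c>0$ with $h=c\Psi_{h}$.

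(b) \emph{The exponent.} By~\eqref{eq:cake} and monotone convergence,
\[
\mu:=\lim_{r\to\infty}h(r)=c\int_{\RR^{n}}\abs{z}^{-\kappa}N_{h}\,dz.
\]
If $\mu=\infty$, then~\eqref{eq:Nh} gives $N_{h}\lesssim r^{-\lambda'}$ for every $\lambda'\in(0,n)$, and the integral is finite. Hence $\mu<\infty$. Now $N_{h}\gtrsim r^{-n\mu/(1+\mu)}$ for $r\ge1$, and finiteness of the integral forces $n\mu/(1+\mu)>2s$. Define
\[
v_{0}=\frac{\mu}{1+\mu},\qquad\theta=nv_{0}-2s\in(0,\kappa),\qquad v=\frac{\mu-h}{1+\mu}=\frac{c}{1+\mu}\,\abs{\cdot}^{-\kappa}*N_{h}.
\]
Then $v=(-\Delta)^{-s}N$ for a positive multiple $N$ of $N_{h}$.

(c) \emph{Regularity and decay.} Regard $h$ as a function on $\RR^{n}$. Up to a constant, the integral in~\eqref{eq:Nh} equals $\int_{0}^{1}\frac{h}{1+h}(tx)\frac{dt}{t}$. As $h(0)=0$, the function $N$ has the local H\"older regularity of $h$. The Riesz potential gains any number of derivatives less than $2s$. Starting from $h\in C^{1/2}$, we conclude that $h$, $v$ and $N$ are smooth. Since $1+h=(1+\mu)(1-v)$ and $h/(1+h)=(v_{0}-v)/(1-v)$, differentiating~\eqref{eq:Nh} yields~\eqref{eq:ODE}.

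Recall that $\abs{\cdot}^{-\kappa}*\jb{\cdot}^{-2s-\theta'}\lesssim\jb{\cdot}^{-\theta'}$ for $0<\theta'<\kappa$. For $0<\theta'<\theta$, formula~\eqref{eq:Nh} gives $N\lesssim\jb{r}^{-2s-\theta'}$, and so $v\lesssim\jb{r}^{-\theta'}$. We may therefore rewrite~\eqref{eq:Nh} as
\begin{equation}\label{eq:tail}
N=Cr^{-2s-\theta}(1-v)^{-2}\exp\Big(-n(1-v_{0})\int_{r}^{\infty}\frac{v}{1-v}\,\frac{d\rho}{\rho}\Big).
\end{equation}
Hence $N\lesssim\jb{r}^{-2s-\theta}$ and $v\lesssim\jb{r}^{-\theta}$. For $R\ge1$, the functions $N_{R}=R^{2s+\theta}N(R\,\cdot)$ and $v_{R}=R^{\theta}v(R\,\cdot)$ satisfy $v_{R}=(-\Delta)^{-s}N_{R}$ and $N_{R}\lesssim\abs{x}^{-2s-\theta}$. We repeat the regularity argument on compact subsets of $\RR^{n}\setminus\{0\}$, now using~\eqref{eq:tail}. It bounds all derivatives of $N_{R}$ and $v_{R}$ there, uniformly in $R$. This proves the decay estimates.

(d) \emph{The velocity.} Let $f$ be a radial Schwartz function. By Bochner's relation, the Fourier transform of $yf$ on $\Rd$ is $-i\eta/2\pi$ times the Fourier transform of $f$ on $\RR^{n}$. It is thus parallel to $\eta$, and $a_{*}(\eta)^{-1}$ acts on it as $\abs{\eta}^{-2s}$. Apply this to the truncated symbols and let $j\to\infty$, using $2s<n$. We obtain
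\[
Q_{*}(yf)=\nabla\big(y\,(-\Delta_{\RR^{n}})^{-s}f\big).
\]
Take $f=\zeta(\cdot/R)N$. As $R\to\infty$, the odd functions $yf$ converge to $yN$ in $\HH^{k}_{b}$ whenever $\sigma<b<\sigma+\theta$ and $b\neq d$. Since $\sigma+\theta<d+1$, Lemma~\ref{lem:weighted} gives $Q_{*}\bar W=\nabla\bar U$.
\end{proof}

\section{The linearized equation}\label{sec:linear}

Fix $0<\eps<\min(\theta,\kappa/2,1)$, so small that $\sigma+\eps<d$ in case $\sigma<d$. Set
\[
\beta:=\sigma+\eps,\qquad\gamma:=\frac{\theta-\eps}{2}.
\]
Then $\beta\ne d$ and $\beta+\eps<d+1$, and $\beta>d$ exactly when $\sigma\ge d$. We abbreviate $\HH^{k}=\HH^{k}_{\beta}$ and $\norm{\cdot}_{k}=\norm{\cdot}_{k,\beta}$. The profile $\bar W$ belongs to every $\HH^{k}$. Fix $\phi\in C^{\infty}_{c}$ with $\int\phi=1$, and define a projection $\Pi:H^{k}_{\beta}\to\HH^{k}$ by
\[
\Pi f=f\quad\text{if }\beta<d,\qquad\Pi f=f-\phi\int f\quad\text{if }\beta>d.
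\]

Let $k\ge k_{0}$ and $w\in\HH^{k}$. The field $Q_{*}w\in H^{k}_{\eps}$ is a limit of gradients, so it is the gradient of a unique vector field $\cU w$ vanishing at the origin. The linearized operator is
\begin{gather*}
\cA:=\Pi(\cT-\cB),\\
\cT w:=-(\sigma+\theta)w-y\cdot\nabla w-\Lie_{\bar U}w,\qquad\cB w:=\Lie_{\cU w}\bar W.
\end{gather*}
By~\eqref{eq:product}, $\cB$ is bounded from $\HH^{k}$ to $H^{k}_{\beta+\gamma}$. If $\beta>d$, integration by parts shows that $w\mapsto\int\cT w$ is bounded on $H^{0}_{\beta}$. So in all cases $(\Pi-1)(\cT-\cB)$ is bounded and of finite rank.

\begin{lem}\label{lem:Garding}
For every sufficiently large $k$ there is $R>0$ such that
\[
\langle\cA w,w\rangle_{k}\le-\gamma\norm{w}_{k}^{2}+R\int_{B_{R}}\abs{w}^{2}dy,\qquad w\in\HH^{k+1}.
\]
\end{lem}

\begin{proof}
If this fails for some $k$, there are $w_{\ell}\in\HH^{k+1}$ with $\norm{w_{\ell}}_{k}=1$ and
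\begin{equation}\label{eq:contra}
\langle\cA w_{\ell},w_{\ell}\rangle_{k}>-\gamma+\ell\int_{B_{\ell}}\abs{w_{\ell}}^{2}dy.
\end{equation}
The left side is bounded, by~\eqref{eq:product} and an integration by parts in the term $y\cdot\nabla w_{\ell}$. Hence $w_{\ell}\to0$ weakly in $\HH^{k}$ and strongly in $H^{k-1}_{\mathrm{loc}}$. Compact operators therefore contribute $o(1)$, and we may drop $\Pi$. Likewise, with $\rho_{j}=\jb{y}^{\beta+j-d/2}$,
\begin{equation}\label{eq:lower}
\int\rho_{j}^{2}\jb{y}^{-c}\abs{\nabla^{j}w_{\ell}}^{2}dy\to0\qquad\text{for }j<k\text{ and }c>0.
\end{equation}

(a) \emph{The transport term.} Let $V=y+\bar U=(1-v)y$. Because $v$ is nonincreasing,
\[
\nabla V=(1-v)\Id-\frac{v'}{r}\,y\otimes y\ \ge\ (1-v)\Id.
\]
In $\nabla^{j}(V\cdot\nabla w)$ there are $j$ terms in which exactly one derivative falls on $V$. Their product with $\nabla^{j}w$ is at least $j(1-v)\abs{\nabla^{j}w}^{2}$. Terms with two or more derivatives on $\bar U$ are covered by~\eqref{eq:lower}. Integrating $V\cdot\nabla\nabla^{j}w$ by parts, we find
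\[
\int\rho_{j}^{2}\,\nabla^{j}\cT w_{\ell}\cdot\nabla^{j}w_{\ell}\,dy\le\int\rho_{j}^{2}\,e_{j}\abs{\nabla^{j}w_{\ell}}^{2}dy+o(1),
\]
where, for a dimensional constant $C$,
\[
e_{j}=-(\sigma+\theta)-j(1-v)+\tfrac12\dive V+\big(\beta+j-\tfrac d2\big)(1-v)\frac{\abs{y}^{2}}{\jb{y}^{2}}+C\abs{\nabla\bar U}.
\]
With $\theta_{1}=\min(\theta,2)$ and a constant $C_{0}$ independent of $j$ and $k$, this gives
\[
e_{j}\le-2\gamma+C_{0}\jb{y}^{-\theta_{1}}-j(1-v_{0})\jb{y}^{-2}.
\]

(b) \emph{The nonlocal term.} We claim that, with $C_{1}$ independent of $k$,
\begin{equation}\label{eq:nonlocal}
\abs{\langle\cB w_{\ell},w_{\ell}\rangle_{k}}\le C_{1}\int\rho_{k}^{2}\jb{y}^{-\theta}\abs{\nabla^{k}w_{\ell}}^{2}dy+o(1).
\end{equation}
If $\sigma>0$, then $\cB$ gains both decay and local regularity (Lemma~\ref{lem:weighted}). It is thus compact, and~\eqref{eq:nonlocal} holds with $C_{1}=0$.

If $\sigma=0$, the same reasoning disposes of every term except the one in which all $k$ derivatives fall on $Q_{*}w_{\ell}$. That term is bounded by a constant independent of $k$ times
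\[
\int\rho_{k}^{2}\jb{y}^{-\theta}\abs{\nabla^{k}Q_{*}w_{\ell}}\abs{\nabla^{k}w_{\ell}}dy.
\]
Inserting the factor $\zeta(y/R')^{2}$ causes an error which tends to $0$ as $R'\to\infty$, uniformly in $\ell$. Put $\omega=\zeta(y/R')\rho_{k}\jb{y}^{-\theta/2}$. The commutator of $\omega$ with $\op{(1-\zeta)q_{*}}$ has order $-1$. Together with the second part of Lemma~\ref{lem:weighted}, this gives
\[
\omega\nabla^{k}Q_{*}w_{\ell}=\op{(1-\zeta)q_{*}}(\omega\nabla^{k}w_{\ell})+o(1)\quad\text{in }L^{2}.
\]
Since $q_{*}$ is bounded, \eqref{eq:nonlocal} follows from Plancherel's theorem.

(c) As $v_{0}<1$, for all large $k$ we have
\[
(C_{0}+C_{1})\jb{y}^{-\theta_{1}}\le\gamma/2+k(1-v_{0})\jb{y}^{-2}\quad\text{on }\Rd.
\]
For such $k$, (a), (b) and~\eqref{eq:lower} yield $\limsup\langle\cA w_{\ell},w_{\ell}\rangle_{k}\le-3\gamma/2$. This contradicts~\eqref{eq:contra}.
\end{proof}

From now on we fix $k\ge k_{0}$ such that Lemma~\ref{lem:Garding} holds for $k$ and for $k+1$.

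\begin{cor}\label{cor:split}
The closure of $\cA$ generates a strongly continuous semigroup on $\HH^{k}$. There is a projection $\pi$, commuting with the semigroup, onto a finite-dimensional space $\cZ$ on which all eigenvalues of $\cA$ have nonnegative real part. Moreover, for some $\gamma_{1}>0$,
\[
\norm{e^{\tau\cA}(1-\pi)w}_{k}\lesssim e^{-\gamma_{1}\tau}\norm{w}_{k},\qquad\tau\ge0.
\]
\end{cor}

\begin{proof}
We have $\abs{V}\le\abs{y}$ and $\abs{\nabla^{j}V}\lesssim\jb{y}^{1-j}$. Solving along the characteristics of $V$ shows that $\cT$ generates a group on $H^{k}_{\beta}$. This group preserves $H^{k+1}_{\beta}$, which is therefore a core. The operator $\Pi(\cT-\cB\Pi)$ is a bounded perturbation of $\cT$. Its group conserves $\int w$ when $\beta>d$, so it restricts to $\HH^{k}$, where its generator is the closure of $\cA$.

The form $R\int_{B_{R}}\abs{w}^{2}$ is represented by a compact operator $\mathcal{K}$ on $\HH^{k}$. By Lemma~\ref{lem:Garding}, $\Vert e^{\tau(\cA-\mathcal{K})}\Vert\le e^{-\gamma\tau}$. By Duhamel's formula, $e^{\tau\cA}-e^{\tau(\cA-\mathcal{K})}$ is compact. Thus the semigroup is quasi-compact. For a quasi-compact semigroup, the spectrum of the generator in $\{\operatorname{Re}z\ge0\}$ consists of finitely many poles of finite algebraic multiplicity, and the semigroup decays exponentially on the kernel of the associated spectral projection~\cite[Section~V.3]{EN}. We take $\pi$ to be this projection, which is real.
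\end{proof}

\section{Blow-up below the critical order}\label{sec:blowup}

Let $A$ be isotropic at $x_{0}$. We use normal coordinates $x\in B_{4r_{0}}$ centred at $x_{0}$, where $r_{0}>0$ may be taken arbitrarily small. The following theorem is a precise version of Theorem~\ref{thm:general}~(2).

\begin{thm}\label{thm:blowup}
There exist $\delta>0$, a time $T\in(0,\infty)$, a solution $u\in C^{\infty}([0,T),H^{\infty})$ of~\eqref{eq:EPDiff} with momentum supported in $B_{r_{0}}$, and a particle trajectory $X(t)$ such that, with $L=(\theta(T-t))^{1/\theta}$,
\[
\abs{X(t)}\le L^{2\delta},\qquad\sup_{\abs{x}<2r_{0}}\abs{L^{\theta}\nabla u(t,x)-\nabla\bar U\Big(\frac{x-X(t)}{L}\Big)}\lesssim L^{\delta}.
\]
The length $T\sqrt{E}$ of the corresponding geodesic can be made arbitrarily small.
\end{thm}

Since $\nabla\bar U(0)=-v_{0}\Id$, Theorem~\ref{thm:general}~(2) follows with $c=v_{0}/\theta$.

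\subsection{Self-similar variables}

We identify the momentum with the components of the one-form density in the chart. Let $\chi\in C^{\infty}_{c}(B_{3r_{0}})$ be radial and equal to $1$ on $B_{2r_{0}}$, and let $Km$ be the coordinate expression of $\chi A^{-1}(\chi m)$. As long as $\supp m\subset B_{2r_{0}}$, we have $u=Km$ on $B_{2r_{0}}$ and $m_{t}+\Lie_{Km}m=0$ on $\Rd$. The operator $\nabla K$ is classical of order $-\sigma$. Its symbol $q(x,\xi)$ and its homogeneous principal symbol $q_{0}(x,\xi)$ vanish for $x\notin B_{3r_{0}}$, and $q_{0}(0,\xi)=q_{*}(\xi)$.

Given a large $\tau_{0}$, put
\[
L=e^{-\tau},\qquad L_{0}=e^{-\tau_{0}},\qquad t=\frac{L_{0}^{\theta}-L^{\theta}}{\theta},\qquad T=\frac{L_{0}^{\theta}}{\theta},
\]
so that $dt=L^{\theta}d\tau$. Let $X$ be a particle trajectory of $u$. With $x=X+Ly$, define $W$ and $U$ by
\[
m=L^{-\sigma-\theta}W(\tau,y),\qquad Km=u(t,X)+L^{1-\theta}U(\tau,y).
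\]
Then $U(\tau,0)=0$, and the equation becomes
\begin{equation}\label{eq:rescaled}
W_{\tau}+(\sigma+\theta)W+y\cdot\nabla W+\Lie_{U}W=0,\qquad\nabla U=\op{q_{\tau}}W,
\end{equation}
where $q_{\tau}(y,\eta)=L^{-\sigma}q(X+Ly,\eta/L)$. We decompose
\[
W=\bar W+w+P\phi,\qquad w:=\Pi W-\bar W\in\bigcap_{j}\HH^{j}.
\]
Here $P=\int W\,dy$ if $\beta>d$, and $P=0$ if $\beta<d$. All constants below are independent of $\tau_{0}$, of $\tau$ and of the solution.

\begin{lem}\label{lem:velocity}
Suppose that $P(\tau_{0})=0$, and that on $[\tau_{0},\tau_{1}]$ we have $\supp m\subset B_{2r_{0}}$, $\abs{X}\le r_{0}$ and $\norm{w}_{k+1}\le1$. Then, on this interval,
\begin{gather*}
E\lesssim L_{0}^{2\eps-2\theta},\qquad\abs{P}\lesssim L^{\eps},\qquad\norm{Km}_{L^{\infty}}\lesssim L^{\eps/2-\theta},\\
\norm{\nabla U-\nabla\bar U-Q_{*}w}_{k+1,0}\lesssim\abs{X}+L^{\eps/2}.
\end{gather*}
\end{lem}

\begin{proof}
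(a) \emph{The symbols.} On the support of $q_{\tau}$ we have $L\jb{y}\lesssim1$, so
\begin{equation}\label{eq:qtau}
\abs{\partial_{y}^{\alpha}\partial_{\eta}^{\alpha'}q_{\tau}}\lesssim\jb{y}^{-\abs{\alpha}}(L+\abs{\eta})^{-\sigma-\abs{\alpha'}}.
\end{equation}
Thus $q_{\tau}$ is bounded in $\Sigma^{\sigma}$, and Lemma~\ref{lem:weighted} gives
\begin{equation}\label{eq:gradU}
\abs{\op{q_{\tau}}(\bar W+w)}\lesssim\jb{y}^{-\eps}.
\end{equation}
Next write $q_{\tau}-q_{*}=q'+q''$, where
\[
q'=q_{0}(X+Ly,\eta)-q_{0}(0,\eta),\qquad q''=L^{-\sigma}(q-q_{0})(X+Ly,\eta/L).
\]
Since $\min(1,\abs{X}+L\abs{y})\le\abs{X}+(L\jb{y})^{\eps/2}$, the symbol $\jb{y}^{-\eps/2}q'$ is $O(\abs{X}+L^{\eps/2})$ in $\Sigma^{\sigma}$. The difference $q-q_{0}$ gains a factor $\min(1,\abs{\xi}^{-1})\le\abs{\xi}^{-\eps/2}$ over the bounds for $q_{0}$. So $q''$ is $O(L^{\eps/2})$ in $\Sigma^{\sigma+\eps/2}$. By Lemma~\ref{lem:weighted},
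\begin{equation}\label{eq:diff}
\norm{\op{q_{\tau}-q_{*}}(\bar W+w)}_{k+1,0}\lesssim\abs{X}+L^{\eps/2}.
\end{equation}

(b) \emph{The energy.} At time $\tau_{0}$ we have $W=\bar W+w$, so $\abs{W}\lesssim\jb{y}^{-\beta}$, and $W$ is supported in $\abs{y}\lesssim1/L_{0}$. We integrate~\eqref{eq:gradU} along segments and recall that $Km$ vanishes outside $B_{3r_{0}}$. This gives $\abs{U}\lesssim\jb{y}^{1-\eps}$ and $\norm{Km}_{L^{\infty}}\lesssim L_{0}^{\eps-\theta}$. Now
\[
E=L_{0}^{d+1-\sigma-2\theta}\int W\cdot U\,dy+u(0,X)\cdot\int m\,dx.
\]
The first term is $O(L_{0}^{2\eps-2\theta})$ because $\beta+\eps<d+1$. The second vanishes if $\beta>d$. If $\beta<d$, it obeys the same bound, since then $\norm{m}_{L^{1}}\lesssim L_{0}^{\eps-\theta}$.

(c) \emph{The mean.} Let $\beta>d$. Each component of $\int m\,dx$ is the inner product, for the metric defined by $A$, of $u$ with a fixed vector field $\chi\partial_{i}$. By conservation of energy, $\abs{\int m\,dx}\lesssim\sqrt{E}\lesssim L_{0}^{\eps-\theta}\le L^{\eps-\theta}$. Hence
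\[
\abs{P}=L^{\sigma+\theta-d}\abs{\int m\,dx}\lesssim L^{\sigma+\eps-d}\le L^{\eps}.
\]
By~\eqref{eq:qtau}, $q_{\tau}$ is $O(L^{\nu-\sigma})$ in $\Sigma^{\nu}$ for $\nu=d-\eps/2$. Lemma~\ref{lem:weighted} with $b=d-\eps/4$ then gives
\begin{equation}\label{eq:mean}
\norm{\op{q_{\tau}}(P\phi)}_{k+1,0}\lesssim L^{\sigma+\eps-d}L^{d-\eps/2-\sigma}=L^{\eps/2}.
\end{equation}

The last assertion of the lemma follows from~\eqref{eq:profile}, \eqref{eq:diff} and~\eqref{eq:mean}. Finally, \eqref{eq:gradU} and~\eqref{eq:mean} give $\abs{\nabla U}\lesssim\jb{y}^{-\eps}+L^{\eps/2}$. Integrating along segments as in (b) bounds $Km$.
\end{proof}

\subsection{Choice of the initial data}

Fix $\delta>0$ with $2\delta<\min(\gamma,\gamma_{1})$ and $6\delta\le\eps$. Using the Jordan form, choose a Euclidean structure on $\cZ$ for which
\begin{equation}\label{eq:adapted}
\cA z\cdot z\ge-\tfrac{\delta}{2}\abs{z}^{2},\qquad z\in\cZ.
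\end{equation}
As $C^{\infty}_{c}\cap\HH^{k}$ is dense in $\HH^{k}$, there is a linear map $\iota:\cZ\to C^{\infty}_{c}\cap\HH^{k}$ with $\pi\iota=\Id$. Let $\BB$ be the product of the closed unit balls of $\cZ$ and $\Rd$, and put $\chi_{0}(y)=\chi(4L_{0}y)$. To $p_{0}=(z_{0},X_{0})\in\BB$ we associate the data
\[
X(\tau_{0})=L_{0}^{2\delta}X_{0},\qquad W(\tau_{0})=\chi_{0}\bar W+\iota\Big(L_{0}^{\delta}z_{0}-\pi\big[(\chi_{0}-1)\bar W\big]\Big).
\]
For large $\tau_{0}$ this defines a smooth momentum supported in $B_{4r_{0}/5}$, and hence an initial velocity in $H^{\infty}$. Since $\chi_{0}\bar W$ is odd, $P(\tau_{0})=0$. Moreover $\norm{(\chi_{0}-1)\bar W}_{k+1}\lesssim L_{0}^{2\gamma}$, so $\norm{w(\tau_{0})}_{k+1}\lesssim L_{0}^{\delta}$. The curve
\[
p(\tau):=\big(L^{-\delta}\pi w(\tau),\,L^{-2\delta}X(\tau)\big)
\]
satisfies $p(\tau_{0})=p_{0}$.

\begin{lem}\label{lem:bootstrap}
There is $\Lambda\ge1$ such that the following holds for all large $\tau_{0}$ and all $p_{0}\in\BB$. As long as $p(\tau)$ remains in $\BB$, the solution can be continued and
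\[
\supp m\subset B_{r_{0}},\qquad\norm{w}_{k+1}\le\Lambda L^{\delta}.
\]
If one of the two components of $p$ has norm $1$ during this time, then its norm has a strictly positive derivative.
\end{lem}

\begin{proof}
Take $\Lambda$ so large that the bound holds at $\tau_{0}$, and require $4\Lambda^{2}L_{0}^{\delta}\le1$. Assume that on $[\tau_{0},\tau_{1}]$ we have $p\in\BB$, $\supp m\subset B_{2r_{0}}$ and $\norm{w}_{k+1}\le2\Lambda L^{\delta}$. Then Lemma~\ref{lem:velocity} applies. We shall improve the last two assumptions, with constants independent of $\Lambda$.

Particles in the support of $m$ move by at most
\[
\int\norm{Km}_{L^{\infty}}L^{\theta}d\tau\lesssim L_{0}^{\eps/2}.
\]
So $\supp m\subset B_{r_{0}}$ if $\tau_{0}$ is large.

Put $Z=U-\bar U$ and $Z_{1}=Z-\cU w$. Both fields vanish at the origin, and
\begin{equation}\label{eq:Z}
\norm{\nabla Z_{1}}_{k+1,0}\lesssim L^{2\delta},\qquad\norm{\nabla Z}_{k+1,0}\lesssim\Lambda L^{\delta}.
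\end{equation}
Subtracting~\eqref{eq:profile} from~\eqref{eq:rescaled} and applying $\Pi$, we obtain $w_{\tau}=\cA w+F$, where
\[
F=-\Pi\Big[\Lie_{Z}w+\Lie_{Z_{1}}\bar W+(\sigma+\theta+y\cdot\nabla+\Lie_{U})(P\phi)\Big].
\]
By~\eqref{eq:product}, \eqref{eq:Z} and the bound on $P$,
\begin{equation}\label{eq:F}
\norm{F}_{k}\lesssim\Lambda^{2}L^{2\delta},\qquad\abs{\langle F,w\rangle_{k+1}}\lesssim\Lambda^{2}L^{2\delta}\norm{w}_{k+1}.
\end{equation}
Note that $\Lambda^{2}L^{2\delta}\le L^{\delta}$. Duhamel's formula and Corollary~\ref{cor:split} give
\[
\norm{(1-\pi)w(\tau)}_{k}\lesssim e^{-\gamma_{1}(\tau-\tau_{0})}L_{0}^{\delta}+\int_{\tau_{0}}^{\tau}e^{-\gamma_{1}(\tau-\tau')}e^{-\delta\tau'}d\tau'\lesssim L^{\delta}.
\]
Since $\abs{\pi w}\le L^{\delta}$, we get $\norm{w}_{k}\lesssim L^{\delta}$. Lemma~\ref{lem:Garding} for $k+1$ and~\eqref{eq:F} now yield
\begin{align*}
\tfrac{d}{d\tau}\norm{w}_{k+1}^{2}&\le-2\gamma\norm{w}_{k+1}^{2}+CL^{2\delta}+CL^{\delta}\norm{w}_{k+1}\\
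&\le-\gamma\norm{w}_{k+1}^{2}+C'L^{2\delta}.
\end{align*}
As $2\delta<\gamma$, it follows that $\norm{w}_{k+1}\le C_{2}L^{\delta}$, with $C_{2}$ independent of $\Lambda$. We fix $\Lambda\ge C_{2}$ and then take $\tau_{0}$ large. The first assertion follows by continuity and Proposition~\ref{prop:local}~(1), because $\norm{m}_{H^{k}}$ stays bounded on bounded intervals of $\tau$.

Write $p=(p_{1},p_{2})$. By~\eqref{eq:adapted}, \eqref{eq:F} and $\abs{X_{\tau}}=L^{\theta}\abs{u(t,X)}\lesssim L^{3\delta}$, we have
\[
\tfrac12\tfrac{d}{d\tau}\abs{p_{1}}^{2}\ge\tfrac{\delta}{2}\abs{p_{1}}^{2}-C\Lambda^{2}L_{0}^{\delta},\qquad\tfrac12\tfrac{d}{d\tau}\abs{p_{2}}^{2}\ge2\delta\abs{p_{2}}^{2}-CL_{0}^{\delta}.
\]
For large $\tau_{0}$ this proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Suppose that $p(\tau)$ leaves $\BB$ for every $p_{0}\in\BB$. Let $\tau_{*}(p_{0})$ be the first time at which $p\in\partial\BB$. By Lemma~\ref{lem:bootstrap} the solution exists slightly beyond $\tau_{*}$, and $p$ leaves $\BB$ immediately after $\tau_{*}$. Continuous dependence on the data then shows that $\tau_{*}$ is continuous. Thus $p_{0}\mapsto p(\tau_{*}(p_{0}))$ is a continuous retraction of $\BB$ onto $\partial\BB$, which contradicts Brouwer's theorem.

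Hence there is $p_{0}$ with $p(\tau)\in\BB$ for all $\tau\ge\tau_{0}$. The corresponding solution exists on $[0,T)$ and satisfies $\abs{X}\le L^{2\delta}$. By~\eqref{eq:Z}, $\norm{\nabla U-\nabla\bar U}_{L^{\infty}}\lesssim L^{\delta}$. This is the asserted estimate, since $\nabla U=L^{\theta}\nabla u$ on $B_{2r_{0}}$. The Christoffel symbols only contribute $O(L^{\theta}\abs{u})=O(L^{\eps/2})$. Finally, $T\sqrt{E}\lesssim L_{0}^{\eps}$ by Lemma~\ref{lem:velocity}.
\end{proof}

\section{Metrics of order less than one half}\label{sec:low}

In this section $A=(1-\Delta)^{s}$, and $M$ is $\Rd$ or $\Td=(\RR/2\pi\mathbb{Z})^{d}$. For $s<1/2$ the method of~\cite{BEK} is not available. We use instead the symmetric structure of the equation, known for $s=0$ from~\cite{CL}.

\subsection{Local well-posedness}

\begin{prop}\label{prop:lowlocal}
For $0\le s<1/2$, all assertions of Proposition~\ref{prop:local} other than (2) remain true.
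\end{prop}

\begin{proof}
The equation reads $m_{t}+\mathcal{P}(m)m=0$, where
\begin{gather*}
\mathcal{P}(m)f=(A^{-1}m)\cdot\nabla f+\sum_{l=1}^{d}S_{l}(m)\Theta_{l}f,\\
S_{l}(m)=e_{l}\otimes m+m\otimes e_{l},\qquad\Theta_{l}=\partial_{l}A^{-1}.
\end{gather*}
The matrices $S_{l}(m)$ are symmetric. The scalar multipliers $\Theta_{l}$ are skew-adjoint and have globally Lipschitz symbols. By Young's inequality on the Fourier side, $[S_{l}(m),\Theta_{l}]$ has $L^{2}$ operator norm $\lesssim\Vert\,\abs{\xi}\hat m\Vert_{L^{1}}\lesssim\norm{m}_{H^{k_{0}}}$. Hence
\[
\abs{\langle\mathcal{P}(m)f,f\rangle_{L^{2}}}\lesssim\norm{m}_{H^{k_{0}}}\norm{f}_{L^{2}}^{2}.
\]
As $\Theta_{l}$ has order at most one, Moser's inequality gives, for $\abs{\alpha}\le k$,
\[
\norm{[\partial^{\alpha},\mathcal{P}(m)]m}_{L^{2}}\lesssim\norm{m}_{H^{k_{0}}}\norm{m}_{H^{k}}.
\]
Also $\norm{\mathcal{P}(m-m')m'}_{L^{2}}\lesssim\norm{m-m'}_{L^{2}}\norm{m'}_{H^{k_{0}}}$. These three bounds imply~\eqref{eq:tame}, and we conclude as before.
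\end{proof}

\subsection{A virial identity}

Let $m$ be a solution on $\Rd$ with compact support, and put $I(t)=\int x\cdot m\,dx$. An integration by parts gives
\begin{equation}\label{eq:virial}
I'=\int m\cdot(u-x\cdot\nabla u)\,dx.
\end{equation}
For any $m\in C^{\infty}_{c}(\Rd,\Rd)$ and $u=(1-\Delta)^{-s}m$, Plancherel's theorem gives
\begin{equation}\label{eq:Pohozaev}
\begin{aligned}
\int m\cdot(u-x\cdot\nabla u)\,dx&=\int\Big(1+\frac d2-s\frac{\abs{\xi}^{2}}{\jb{\xi}^{2}}\Big)\jb{\xi}^{-2s}\abs{\hat m}^{2}\frac{d\xi}{(2\pi)^{d}}\\
&\ge\Big(1+\frac d2-s\Big)\int m\cdot u\,dx.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:virial}
\begin{enumerate}
\item Let $M=\Rd$ and $0\le s<d/2+1$. Let $m_{0}=-xf$, where $f\in C^{\infty}_{c}$ is radial, nonnegative and not identically zero. Then the lifespan of the solution is at most $\abs{I(0)}/((1+d/2-s)E)$.
\item Let $M=\Td$ and $0\le s<1/2$. Then some smooth solution has finite lifespan.
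\end{enumerate}
\end{prop}

\begin{proof}
(1) By uniqueness the solution is equivariant under the orthogonal group, and so is its flow. By~\eqref{eq:transport}, $m(t)$ has compact support and points towards the origin. Thus $I\le0$, while $I'\ge(1+d/2-s)E$ by~\eqref{eq:virial} and~\eqref{eq:Pohozaev}.

(2) A solution on the circle gives the solution $u(t,x_{1})e_{1}$ on $\Td$, so let $d=1$. Take $m_{0}(x)=f(x/a)$ on $[-\pi,\pi]$, where $0<a\le1$ and $f\in C^{\infty}_{c}(-1,1)$ is odd, nonzero and nonpositive on $[0,1]$. Then $m$ remains odd, and nonpositive on $[0,\pi]$. The same holds for $u$, because for $s>0$ the operator $A^{-1}$ is a positive average of the heat semigroup. Hence $\supp m\subset[-a,a]$, and $I=\int_{-\pi}^{\pi}xm\,dx=-\int\abs{xm}dx$ satisfies~\eqref{eq:virial}.

On $[-2,2]$, the kernel of $A^{-1}$ differs from the kernel on the line by a smooth function. This difference contributes to $I'$ and to $E$ terms of the form $\iint m(x)m(x')F(x,x')\,dx\,dx'$ with fixed smooth $F$. Since $m$ is odd, we may replace $F$ by its part that is odd in each variable, which is $O(\abs{xx'})$. So these terms are $O(I^{2})$, and~\eqref{eq:Pohozaev} gives
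\[
I'\ge E-CI^{2},
\]
with $C$ independent of $a$. Now $I(0)^{2}\lesssim a^{4}$, whereas $E\ge\norm{m_{0}}_{L^{2}}^{4}/\norm{m_{0}}_{H^{s}}^{2}\gtrsim a^{1+2s}$. For small $a$ we thus have $CI(0)^{2}\le E/2$. Then $\abs{I}$ decreases and $I'\ge E/2$ throughout the lifespan. As $I\le0$, the lifespan is finite.
\end{proof}

\begin{rem}
For the homogeneous operator $(-\Delta)^{s}$ with $0\le s<d/2+1$, the same computation gives $I'=(1+d/2-s)E$. So a nonzero smooth radial solution with compactly supported, inward-pointing momentum cannot be global. This includes the range $0<s<1$ left open in~\cite{BHPV}.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By right invariance it suffices to consider geodesics starting at the identity. Part (1) follows from Propositions~\ref{prop:local} and~\ref{prop:lowlocal}. Part (2) follows from Theorem~\ref{thm:critical} if $s\ge d/2+1$, from Theorem~\ref{thm:blowup} if $1/2\le s<d/2+1$, and from Proposition~\ref{prop:virial} if $s<1/2$.
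\end{proof}

\section{Conclusions and Outlook}

The Sobolev metric of order $s$ is geodesically complete exactly when $s\ge d/2+1$. We have shown this for all $s\ge0$ on $\Rd$ and $\Td$, and for all $s\ge1/2$ on closed manifolds. For $1/2\le s<d/2+1$ the obstruction is local: incomplete geodesics of arbitrarily small length arise from momenta supported near any prescribed point.

Two questions are not answered here. The first concerns subcritical operators which are nowhere isotropic. For classical operators, isotropy enters our proof only through the construction of the profile, and we do not know whether a suitable profile exists for a general principal symbol. The second concerns the orders $s<1/2$ on curved manifolds, where the nonlocal part $\cB$ of the linearized operator becomes unbounded.

\appendix

\section{Weighted estimates for singular symbols}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:weighted}]
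Let $c_{j}$ be the sequence~\eqref{eq:dyadic} of $f$, so that $\int_{\Omega_{j}}\abs{f}\lesssim2^{j(d-b)}c_{j}$. Put $\mu=\min(b,\abs{b-d},d+1-b)>0$ and $\tilde c_{i}=\sum_{j}2^{-\mu\abs{i-j}}c_{j}$. Then $\norm{\tilde c}_{\ell^{2}}\lesssim\norm{f}_{k,b}$.

(a) \emph{Averages of $f$.} We claim that, if $\abs{g(z)}+\abs{\nabla g(z)}\lesssim\jb{z}^{-d}$, then
\begin{equation}\label{eq:average}
\abs{2^{-id}\int g(2^{-i}z)f(z)\,dz}\lesssim2^{-ib}\tilde c_{i},\qquad i\ge0.
\end{equation}
The region $\abs{z}>2^{i}$ contributes at most a multiple of $\sum_{j\ge i}2^{-jb}c_{j}$. If $b<d$, the region $\abs{z}\le2^{i}$ contributes at most a multiple of $2^{-id}\sum_{j\le i}2^{j(d-b)}c_{j}$. If $b>d$, we write $g(2^{-i}z)=g(0)+O(2^{-i}\abs{z})$ in that region and use $\int_{\abs{z}\le2^{i}}f=-\int_{\abs{z}>2^{i}}f$. The contribution is then at most a multiple of
\[
2^{-id}\sum_{j\ge i}2^{j(d-b)}c_{j}+2^{-i(d+1)}\sum_{j\le i}2^{j(d+1-b)}c_{j}.
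\]
Each of these sums is bounded by $2^{-ib}\tilde c_{i}$, which proves~\eqref{eq:average}.

To estimate $\op{q}f$ on $\Omega_{j}$, we decompose
\[
q=\big(1-\zeta(2^{j}\eta)\big)q+\sum_{i\ge j}q_{i},\qquad q_{i}=\big(\zeta(2^{i}\eta)-\zeta(2^{i+1}\eta)\big)q.
\]

(b) \emph{Low frequencies.} The kernel of $\op{q_{i}}$ is $2^{i(\nu-d)}g_{i}(y,2^{-i}(y-z))$, where the functions $\jb{y}^{\abs{\alpha}}\partial_{y}^{\alpha}g_{i}(y,\cdot)$ are bounded in the Schwartz space for each $\alpha$. For $y\in\Omega_{j}$ and $i\ge j$ we have $\abs{2^{-i}y}\le2$. Hence~\eqref{eq:average} gives, for every $\alpha$,
\[
\abs{\partial^{\alpha}\op{q_{i}}f(y)}\lesssim2^{-j\abs{\alpha}}\,2^{-i(b-\nu)}\tilde c_{i}.
\]
Since $b>\nu$, the series converges in $C^{\infty}(\Omega_{j})$. Its contribution to the dyadic sequence of $\op{q}f$ in $H^{k}_{b-\nu}$ is at most a multiple of $\sum_{i\ge j}2^{-(i-j)(b-\nu)}\tilde c_{i}$, which is square summable in $j$.

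(c) \emph{High frequencies.} Rescale $y$ by $2^{j}$ and $\eta$ by $2^{-j}$. Near $2^{-j}\Omega_{j}$, the symbol $(1-\zeta(2^{j}\eta))q$ becomes $2^{j\nu}$ times a symbol which is bounded in $S^{-\nu}_{1,0}$ uniformly in $j$. Split $f(2^{j}\cdot)$ by a cutoff which equals $1$ near the closure of $2^{-j}\Omega_{j}$ and is supported in $2^{-j}(\Omega_{j-1}\cup\Omega_{j}\cup\Omega_{j+1})$, with $\Omega_{-1}=\emptyset$. By the $H^{k}$-boundedness of $S^{0}_{1,0}$, the near part contributes at most a multiple of $\tilde c_{j}$ to the dyadic sequence. On the far part the kernel is smooth and rapidly decreasing, so~\eqref{eq:average} with $i=j$ gives the same bound for all derivatives. Summing over $j$ proves the estimate.

For the second assertion, the terms $\op{q_{i}}f$ with $i\ge0$ sum to a smooth function on $B$, as in (b). The kernel of $\op{(1-\zeta)q}$ is smooth and rapidly decreasing on $B\times\supp(1-\tilde\omega)$. Finally, $\op{(1-\zeta)q}$ maps $H^{k}$ to $H^{k+\nu}$.
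\end{proof}

\end{document}
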